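\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim}{Claim}

\theoremstyle{definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}

\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}\nolimits}

\newcommand{\C}{\mathfrak C}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Autf}{\mathrm{Autf}}
\newcommand{\Gal}{\mathrm{Gal}_L}
\newcommand{\bdd}{\mathrm{bdd}}
\newcommand{\dcl}{\mathrm{dcl}}
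\newcommand{\acl}{\mathrm{acl}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\cb}{\mathrm{Cb}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\gen}[1]{\langle #1\rangle}

\title[Non-elimination of hyperimaginaries]{Non-elimination of Hyperimaginaries in simple one-based theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
There is a countable simple theory, one-based and hence CM-trivial, which does not eliminate hyperimaginaries and in which Lascar strong types differ from strong types. In fact, every compact group is the Lascar group of a simple one-based theory. In a second countable one-based theory even weak elimination fails, as do stable forking and the equality of forking and thorn-forking.
\end{abstract}

\maketitle

\section{Introduction}

Forking in a stable theory is controlled by imaginaries. The canonical base of a type is a set of imaginaries, and the non-forking extensions of a type are told apart by definable finite equivalence relations, that is, by strong types.

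In a simple theory type-definable equivalence relations take the place of definable ones. Canonical bases are {\em hyperimaginaries} \cite{HKP}, and the independence theorem holds for {\em Lascar} strong types \cite{KP}. Both complications disappear if every hyperimaginary is {\em eliminable}, that is, interdefinable with a sequence of imaginaries. Whether they ever really occur has been a problem since the beginning of the subject:
\begin{question}
Is every hyperimaginary of a simple theory eliminable? In particular, do Lascar strong types and strong types agree in simple theories?
\end{question}
Elimination holds in stable theories \cite{PP} and in supersimple theories \cite{BPW}. Lascar strong types are strong types in low theories \cite{Bu,Sh}, and small theories eliminate {\em finitary} hyperimaginaries, those coming from finite tuples \cite{Kim98}. The known negative examples give up either simplicity, as in Casanovas and Wagner \cite{CW}, or full first-order logic, as in Pourmahdian and Wagner \cite{PoW}. Every compact group is the Lascar group of some theory (see \cite{Zi}), but no simple first-order theory was known whose Lascar group is not profinite.

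Our starting point is a theorem of Palac\'\i n and Wagner \cite[Theorem 3.5]{PW}: each hyperimaginary of a simple CM-trivial theory is interbounded with a sequence of finitary ones. They deduce full elimination under the additional hypothesis that finitary hyperimaginaries are eliminable, and they point out that the question is open even for one-based theories.

We shall answer both parts of the question negatively, already for one-based theories. To every $\sigma$-compact locally compact group $G$ we attach a complete first-order theory $T_G$. It is simple and one-based, and it is countable if $G$ is second countable. For compact $G$ its Lascar group is $G$ (Theorem \ref{lascar}), so the Lascar groups of simple theories are exactly the compact groups. For the circle group, Lascar strong types differ from strong types. For $G=\R$ there is a finitary hyperimaginary which is not even interbounded with a sequence of imaginaries (Theorem \ref{main}). Thus the finitary hyperimaginaries in the theorem of Palac\'\i n and Wagner cannot be replaced by imaginaries, and the additional hypothesis in their corollary cannot be dropped. We do not decide whether their theorem holds without CM-triviality.

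A model of $T_G$ carries a hidden $G$-valued difference function, which is approximated by binary relations. The obstacle to simplicity is that one existential quantifier tends to turn approximate inequalities into an exact one, which defines an order. We therefore allow a point $x$ to violate the approximations, by at most $2^{-j}$, with respect to its image $f_j(x)$ under a unary function. This provides extra solutions for existential formulas. Each violation must in turn be certified by further relations, so that the existence of a solution is never decided by an exact inequality. Encoding a distance by binary relations in a model completion goes back to \cite{CW}, and the simplicity of generic unary functions is well known (see \cite{KR}). The new ingredient is the system of violations and certificates.

Two other descriptions of forking are known to depend on hyperimaginaries. Kim \cite{Kim01} proved stable forking for one-based theories which eliminate them. Forking agrees with the thorn-forking of Onshuus \cite{On} in simple theories which eliminate them \cite{Ad,Ea}, or just eliminate them weakly \cite{BH}.
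\begin{question}
Does every one-based simple theory have stable forking? Does forking agree with thorn-forking in every simple theory?
\end{question}
Freitag and Mutchnik \cite{FM} have recently refuted the general stable forking conjecture. Their example is supersimple, so it eliminates hyperimaginaries and answers neither part. In the last section we shall see that $T_\R$ answers both negatively.

\section{Preliminaries}

We write $\C$ for the monster model of the complete theory under discussion. Sets, tuples and models are small, and they are called {\em real} if they lie in the home sort. The closures $\dcl$ and $\bdd$ are taken among hyperimaginaries, and $\dcl^{eq}$ and $\acl^{eq}$ among imaginaries. We use freely the basic properties of independence and canonical bases in simple theories \cite{HKP,Wa}.

\begin{definition}
A hyperimaginary is {\em finitary} if it is definable over a finite real tuple. It is {\em eliminable} if it is interdefinable with a sequence of imaginaries, and {\em weakly eliminable} if it is interbounded with one.
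\end{definition}

\begin{definition}
A simple theory is {\em one-based} if $A\ind_{\bdd(A)\cap\bdd(B)}B$ for all sets $A,B$ of hyperimaginaries. It is {\em CM-trivial} if $\cb(a/A)\subseteq\bdd(\cb(a/B))$ whenever $A\subseteq B$ and $\bdd(aA)\cap\bdd(B)=\bdd(A)$.
\end{definition}

One-based theories are CM-trivial, since there $A\subseteq B$ gives
$$\cb(a/A)\subseteq\bdd(a)\cap\bdd(B)\subseteq\bdd(\cb(a/B)).$$

\begin{fact}\label{kimpillay}\cite[Theorem 4.2]{KP}
Let $\ind^*$ be an invariant ternary relation on real sets which satisfies symmetry, transitivity, extension, finite character and local character. Suppose that it also satisfies the independence theorem over models: if $M\subseteq A\cap B$ is a model, $A\ind^*_MB$, $c_1\equiv_Mc_2$, $c_1\ind^*_MA$ and $c_2\ind^*_MB$, then there is $c$ with $c\equiv_Ac_1$, $c\equiv_Bc_2$ and $c\ind^*_MAB$. Then the theory is simple, and $\ind^*$ is forking independence.
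\end{fact}

Let $\Autf(\C)$ be the group generated by the automorphisms which fix some model pointwise. Its orbits are the Lascar strong types, and $\Gal(T)=\Aut(\C)/\Autf(\C)$ is the {\em Lascar group}.

\begin{fact}\label{galois}\cite{CLPZ,Kim98,Zi}
Let $m$ enumerate a model $M$. The class of $\sigma$ in $\Gal(T)$ depends only on $\tp(\sigma m/M)$, and $\Gal(T)$ is a topological group for the quotient topology coming from the compact space of these types. If $T$ is simple, $\Gal(T)$ is compact Hausdorff.
\end{fact}

From now on $G$ is a $\sigma$-compact locally compact Hausdorff group. Put $\bar G=G$ if $G$ is compact. Otherwise let $\bar G=G\cup\{\infty\}$ be the one-point compactification, with $\infty^{-1}=\infty$ and $u\infty=\infty$ for $u\in G$. Inversion on $\bar G$ and multiplication $G\times\bar G\to\bar G$ are continuous. Statements about $\infty$ are to be ignored when $G$ is compact.

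\begin{definition}
A {\em cocycle} on a set $X$ is a map $g:X^2\to\bar G$ such that $g(x,x)=1$, $g(y,x)=g(x,y)^{-1}$, and
$$g(x,z)=g(x,y)g(y,z)\quad\text{whenever }g(x,y)\in G.$$
The classes of the equivalence relation $g(x,y)\in G$ are its {\em galaxies}.
\end{definition}

Choosing a base point in every galaxy, we obtain {\em coordinates} $\theta:X\to G$ with $g(x,y)=\theta(x)^{-1}\theta(y)$ inside each galaxy. Coordinates on a subset extend to $X$. Conversely, a map $\theta$ and a partition of $X$ (with only one part if $G$ is compact) define a cocycle. In particular, given $c\in X$ and $u\in G$, we can extend $g$ to a new point $b$ by $g(b,z)=u\,g(c,z)$ for $z\in X$.

\begin{lemma}\label{freecocycle}
Let any two of the sets $X_1,\dots,X_n$ intersect in $C$, and let $g_i$ be cocycles on $X_i$ which agree on $C$. Then the $g_i$ have a common extension $g$ which is {\em free over $C$}, in the sense that for non-compact $G$ a galaxy meeting two of the $X_i$ also meets $C$. It is unique, unless $G$ is compact and $C$ is empty.
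\end{lemma}
\begin{proof}
Choose coordinates on $C$ and extend them to each $X_i$. Merge galaxies of different $X_i$ if they share a point of $C$, and merge all of them if $G$ is compact. This defines $g$. For uniqueness, take $x\in X_i$ and $y\in X_k$ with $i\ne k$. If the galaxy of $x$ contains some $c\in C$, then $g(x,y)=g_i(x,c)g_k(c,y)$. Otherwise $g(x,y)=\infty$.
\end{proof}

\section{A model completion for approximate cocycles}

Fix a uniformly dense set $\D$ of continuous functions $\bar G\to\R$, none of which vanishes at $1$ or at $\infty$. If $G$ is second countable, take $\D$ countable. The language $L$ consists of a binary relation symbol $R_\alpha$ for each $\alpha\in\D$ and a unary function symbol $f_j$ for each $j<\omega$.

A {\em literal} $\lambda(x,y)$ is a formula $R_\alpha(x,y)$ or $R_\alpha(y,x)$, or the negation of one. We attach to it a continuous function $\hat\lambda$ on $\bar G$. This is $u\mapsto\alpha(u)$ for $R_\alpha(x,y)$ and $u\mapsto\alpha(u^{-1})$ for $R_\alpha(y,x)$, and negation changes the sign. Put
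$$U_\lambda=\{u\in\bar G:\hat\lambda(u)>1\}\quad\text{and}\quad F_\lambda=\{u\in\bar G:\hat\lambda(u)\ge-1\}.$$
By Urysohn's lemma and the density of $\D$, we have:
\begin{equation}\label{separate}
\begin{gathered}
\text{if $F\subseteq U\subseteq\bar G$ with $F$ closed and $U$ open, then}\\
F\subseteq U_\lambda\subseteq F_\lambda\subseteq U\text{ for some literal }\lambda.
\end{gathered}
\end{equation}
As $G$ is $\sigma$-compact, we can thus fix literals $\rho_j$ for $j<\omega$ such that $F_{\rho_j}\subseteq G$, and every $u\in G$ lies in $U_{\rho_j}$ for all large $j$. Let $Q_j=\bigcup_{i<j}F_{\rho_i}$, a compact subset of $G$.

\begin{lemma}\label{certificates}
For every literal $\lambda$ and every $j<\omega$ there is a finite set $\Sigma(\lambda,j)$ of pairs of literals with the following properties.
\begin{enumerate}
\item If $u\in Q_j$, $v\in\bar G$ and $\hat\lambda(uv)\ge0$, then $(u,v)\in U_\chi\times U_\kappa$ for some $(\chi,\kappa)\in\Sigma(\lambda,j)$.
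\item If $(\chi,\kappa)\in\Sigma(\lambda,j)$ and $(u,v)\in F_\chi\times F_\kappa$, then $u\in G$ and $\hat\lambda(uv)>-2^{-j}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The compact set $P=\{(u,v)\in Q_j\times\bar G:\hat\lambda(uv)\ge0\}$ is contained in the open set $W=\{(u,v)\in G\times\bar G:\hat\lambda(uv)>-2^{-j}\}$. By (\ref{separate}), every point of $P$ lies in an open box $U_\chi\times U_\kappa$ with $F_\chi\times F_\kappa\subseteq W$. Finitely many of these boxes cover $P$.
\end{proof}

We fix such sets $\Sigma(\lambda,j)$. In an $L$-structure, write $x\to_jy$ if $f_j(x)=y\ne x$, and call this an {\em arrow of level $j$}. Two points are {\em adjacent} if there is an arrow between them in either direction. A {\em sink} is a point fixed by all the $f_j$. The substructure generated by $A$, possibly empty, is denoted by $\gen A$. As the functions are unary, a union of substructures is a substructure.

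\begin{definition}
Let $\K$ be the class of $L$-structures which satisfy the following conditions.
\begin{enumerate}
\item[(A1)] There is no directed cycle of arrows, and there is at most one arrow between two given points.
\item[(A2)] There is a cocycle $g$ such that for every literal $\lambda$
$$\lambda(x,y)\quad\Rightarrow\quad\hat\lambda(g(x,y))\ge-\varepsilon(x,y).$$
Here $\varepsilon(x,y)=2^{-j}$ if $x$ and $y$ are joined by an arrow of level $j$, and $\varepsilon(x,y)=0$ if they are not adjacent.
\item[(A3)] If $x\to_jy$, then $\rho_j(x,y)$.
\item[(A4)] If $x\to_iy$ and $x\to_jz$ with $i<j$, and $\lambda(x,z)$ holds, then $\chi(x,y)\land\kappa(y,z)$ holds for some $(\chi,\kappa)\in\Sigma(\lambda,j)$.
\end{enumerate}
\end{definition}

Condition (A2) holds for $(x,y)$ if and only if it holds for $(y,x)$. Applied to $\lambda$ and to its negation, it gives
\begin{equation}\label{sandwich}
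g(x,y)\in U_\lambda\quad\Rightarrow\quad\lambda(x,y)\quad\Rightarrow\quad g(x,y)\in F_\lambda.
\end{equation}
Hence by (\ref{separate}), for closed $F\subseteq\bar G$ the condition $g(x,y)\in F$ is equivalent to the partial type $\{\lambda(x,y):F\subseteq U_\lambda\}$. In particular the cocycle is unique, and it is preserved by embeddings. By (A3), adjacent points lie in the same galaxy.

The {\em sign rule} is the prescription that $R_\alpha(x,y)$ holds if and only if $\alpha(g(x,y))\ge0$. A pair {\em follows the sign rule} if it does so in both orders and for all $\alpha$. A literal $\lambda$ made true by the sign rule satisfies $\hat\lambda(g(x,y))\ge0$, in accordance with (A2). By the choice of $\D$, a non-adjacent pair with $g(x,y)\in\{1,\infty\}$ always follows the sign rule. This includes the case $x=y$.

\begin{lemma}\label{universal}
The class $\K$ is axiomatized by universal sentences.
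\end{lemma}
\begin{proof}
It is enough to show closure under substructures and ultraproducts. The first is clear. Conditions (A1), (A3) and (A4) are first-order, the last because $\Sigma(\lambda,j)$ is finite. In an ultraproduct of structures $M_i\in\K$ with cocycles $g_i$, let $g(x,y)$ be the ultralimit of $g_i(x_i,y_i)$ in the compact space $\bar G$. This is a cocycle by continuity. Moreover $\varepsilon(x,y)$ is the ultralimit of $\varepsilon(x_i,y_i)$. Indeed, if $x$ and $y$ are not adjacent, then for each $j$ almost no pair $x_i,y_i$ is joined by an arrow of level $j$, so the limit is $0$. Thus (A2) passes to the limit.
\end{proof}

\begin{lemma}\label{glue}
Let $X$ be the union of structures $A_1,\dots,A_n\in\K$, any two of which intersect in a common substructure. Let $g$ be a cocycle on $X$ extending their cocycles. If the pairs contained in no $A_i$ are made to follow the sign rule, then $X\in\K$, with cocycle $g$.
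\end{lemma}
\begin{proof}
Each instance of (A1), (A3) or (A4) involves only points of a single $\gen x$, and so lies in some $A_i$. The same $A_i$ takes care of (A2) for the pairs it contains. The remaining pairs satisfy (A2) by the sign rule.
\end{proof}

In particular, we may add to any member of $\K$ a sink in any position allowed by the cocycle, following the sign rule with all other points. Also, two members of $\K$ which intersect in a common substructure $C$ have a {\em free amalgam} over $C$, obtained from Lemmas \ref{freecocycle} and \ref{glue}. It is unique if $G$ is not compact.

The next proposition is the heart of the construction. It says that finitely many relations among the parameters guarantee the existence of a point with prescribed behaviour.

\begin{proposition}\label{onepoint}
Let $a,c_1,\dots,c_n$ be distinct points of $N\in\K$, with no arrow from any $c_k$ to $a$. Let $\xi(x,\bar y)$ be a finite conjunction of literals $\lambda(x,y_k)$ and equations $f_j(x)=y_k$ or $f_j(x)=x$, true of $(a,\bar c)$. Then there is a finite conjunction $\psi(\bar y)$ of literals $\kappa(y_k,y_l)$ with $k\ne l$, true of $\bar c$, with the following property. Whenever distinct points $c'_1,\dots,c'_n$ of some $M\in\K$ satisfy $\psi$, there is an extension $M\cup\{a'\}\in\K$ with $a'\notin M$ in which $\xi(a',\bar c')$ holds.
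\end{proposition}
\begin{proof}
If $n=0$, add any sink. If $n>0$ and no $c_k$ is in the galaxy of $a$, then $\xi$ contains no equation $f_j(x)=y_k$, and its literals satisfy $\hat\lambda(\infty)>0$. So we may take $\psi$ trivial and add a sink in a new galaxy.

Otherwise, reorder $\bar c$ so that $c_1,\dots,c_m$ are its points in the galaxy of $a$. Arrange that those receiving an arrow from $a$ are $c_1,\dots,c_r$, with levels $j_1<\dots<j_r$; possibly $r=0$. Choose $j_{r+1}<\dots<j_m$, larger than $j_1,\dots,j_r$ and than the index of any function symbol in $\xi$, such that $g(a,c_k)\in U_{\rho_{j_k}}$ for $r<k\le m$. By (A3) and (\ref{sandwich}), $\rho_{j_k}(a,c_k)$ holds for all $k\le m$. Put $u=g(a,c_1)\in G$.

\begin{claim}
If $k<l\le m$ and $\lambda(a,c_l)$ holds, then $\chi(a,c_k)\land\kappa(c_k,c_l)$ holds for some $(\chi,\kappa)\in\Sigma(\lambda,j_l)$.
\end{claim}
\noindent{\em Proof of Claim.} For $l\le r$ this is (A4). For $l>r$ the points $a$ and $c_l$ are not adjacent, so
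$$\hat\lambda\big(g(a,c_k)g(c_k,c_l)\big)=\hat\lambda(g(a,c_l))\ge0.$$
Since $g(a,c_k)\in F_{\rho_{j_k}}\subseteq Q_{j_l}$, we conclude by Lemma \ref{certificates}(1) and (\ref{sandwich}).\hfill$\diamond$\medskip

Choose such a pair $(\chi_{k,l,\lambda},\kappa_{k,l,\lambda})$ in each case. By downward induction on $k=m,\dots,1$ we define finite sets $\Lambda_k$ of literals true of $(a,c_k)$. The set $\Lambda_k$ consists of
\begin{itemize}
\item the literal $\rho_{j_k}$,
\item the literals $\lambda$ such that $\lambda(x,y_k)$ is a conjunct of $\xi$, and
\item the literals $\chi_{k,l,\lambda}$ for $k<l\le m$ and $\lambda\in\Lambda_l$.
\end{itemize}
Next, let $\lambda(x,y_l)$ be a conjunct of $\xi$ with $l>m$. Then $\hat\lambda(\infty)>0$. By (\ref{separate}) there is a literal $\kappa_{l,\lambda}$ with
$$\infty\in U_{\kappa_{l,\lambda}}\quad\text{and}\quad F_{\kappa_{l,\lambda}}\subseteq\{v\in\bar G:\hat\lambda(uv)>0\}.$$
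It holds of $(c_1,c_l)$, as $g(c_1,c_l)=\infty$. Let $\psi$ be the conjunction of these literals $\kappa_{l,\lambda}(y_1,y_l)$ and of all $\kappa_{k,l,\lambda}(y_k,y_l)$ with $k<l\le m$ and $\lambda\in\Lambda_l$. Then $\psi(\bar c)$ holds.

Now let $\bar c'$ in $M$ be as in the statement. Add a point $a'$, and extend the cocycle by
$$g(a',z)=u\,g(c'_1,z)\quad\text{for }z\in M.$$
Put $f_{j_k}(a')=c'_k$ for $k\le m$, and $f_j(a')=a'$ for all other $j$. Declare the literals in $\Lambda_k$ true of $(a',c'_k)$; this is consistent, since they are all true of $(a,c_k)$. Decide every other atomic relation involving $a'$ by the sign rule.

The equations of $\xi$ hold by the choice of the levels. Its literals in $(x,y_k)$ with $k\le m$ belong to $\Lambda_k$. If $\lambda(x,y_l)$ is a conjunct with $l>m$, then $\kappa_{l,\lambda}(c'_1,c'_l)$ gives $\hat\lambda(g(a',c'_l))>0$, so $\lambda(a',c'_l)$ holds by the sign rule. Thus $\xi(a',\bar c')$ holds.

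It remains to check the axioms at $a'$. Condition (A1) holds because the $c'_k$ are distinct and $a'$ receives no arrow. Condition (A3) holds because $\rho_{j_k}\in\Lambda_k$.

For (A2) we need only consider $\lambda(a',c'_l)$ with $l\le m$ and $\lambda\in\Lambda_l$. If $l=1$, then $g(a',c'_1)=u=g(a,c_1)$, and (A2) in $N$ gives
$$\hat\lambda(u)\ge-\varepsilon(a,c_1)\ge-2^{-j_1}.$$
If $l>1$, let $(\chi,\kappa)=(\chi_{1,l,\lambda},\kappa_{1,l,\lambda})$. Then $u\in F_\chi$ because $\chi(a,c_1)$ holds in $N$, and $g(c'_1,c'_l)\in F_\kappa$ because $\kappa(c'_1,c'_l)$ holds in $M$. Lemma \ref{certificates}(2) gives $\hat\lambda(g(a',c'_l))>-2^{-j_l}$, as required. In particular (\ref{sandwich}) is valid in $M\cup\{a'\}$.

For (A4), let $k<l\le m$ and suppose $\lambda(a',c'_l)$. If $\lambda\in\Lambda_l$, then $\chi_{k,l,\lambda}(a',c'_k)$ holds by the definition of $\Lambda_k$, and $\kappa_{k,l,\lambda}(c'_k,c'_l)$ holds by $\psi$. If not, $\lambda$ comes from the sign rule, so $\hat\lambda\big(g(a',c'_k)g(c'_k,c'_l)\big)\ge0$. As $g(a',c'_k)\in F_{\rho_{j_k}}\subseteq Q_{j_l}$, Lemma \ref{certificates}(1) and (\ref{sandwich}) provide the required pair.
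\end{proof}

\begin{theorem}\label{qe}
The existentially closed members of $\K$ are the models of a complete theory $T_G$ with quantifier elimination.
\end{theorem}
\begin{proof}
Fix a quantifier-free formula $\varphi(\bar x,\bar y)$. Call a quantifier-free formula $\psi(\bar y)$ {\em sufficient} if, whenever $M\in\K$ satisfies $\psi(\bar b)$, some extension of $M$ in $\K$ satisfies $\exists\bar x\,\varphi(\bar x,\bar b)$. We first show that if $N\in\K$ satisfies $\varphi(\bar a,\bar b)$, then $\bar b$ satisfies a sufficient formula.

By a {\em description} of a finite set $X\subseteq N$ we mean a finite conjunction in variables $(v_c:c\in X)$, true of $X$, which consists of all inequations $v_c\ne v_d$ for $c\ne d$, some equations $f_j(v_c)=v_d$, and some literals $\lambda(v_c,v_d)$ with $c\ne d$. Let $X$ consist of $\bar a$, $\bar b$ and the values at $(\bar a,\bar b)$ of all subterms of $\varphi$. The formulas $R_\alpha(v,v)$ are decided in $\K$, so some description $\Delta$ of $X$ implies $\varphi$ in $\K$, in the variables corresponding to $\bar a$ and $\bar b$.

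Put $Y=X\cap\gen{\bar b}$. If $X\ne Y$, then by (A1) some $a\in X\setminus Y$ receives no arrow from $X\setminus Y$. It receives none from $Y$ either. So apart from inequations, the conjuncts of $\Delta$ involving $v_a$ form a formula $\xi$ as in Proposition \ref{onepoint}. Delete all conjuncts involving $v_a$, and add the formula given by the proposition. We obtain a description of $X\setminus\{a\}$, any realization of which in a member of $\K$ extends to a realization of $\Delta$ in a larger member. This step adds no new points. Repeating it, we reach a description $\Delta_0$ of $Y$ with the same property. Write each $c\in Y$ as $t_c(\bar b)$ for a term $t_c$. Then
$$\Delta_0(t_c(\bar y):c\in Y)\land\bigwedge_iy_i=t_{b_i}(\bar y)$$
is sufficient, and true of $\bar b$.

By Lemma \ref{universal} and compactness, $\varphi$ implies in $\K$ a finite disjunction $\psi_\varphi$ of sufficient formulas, which is again sufficient. Hence a member of $\K$ is existentially closed if and only if it satisfies $\forall\bar y\,(\psi_\varphi\to\exists\bar x\,\varphi)$ for all $\varphi$. In the resulting theory $\exists\bar x\,\varphi$ is equivalent to $\psi_\varphi$, which gives quantifier elimination. The theory is consistent, since every member of a universal class embeds in an existentially closed one. It is complete, since $L$ has no constants.
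\end{proof}

From now on $\C$ is the monster model of $T_G$. By Theorem \ref{qe}, if $A$ is a substructure of $\C$ and $A\subseteq B\in\K$, then $B$ embeds into $\C$ over $A$.

\section{Simplicity and one-basedness}

For a real set $A$, put $\cl(A)=\gen A$ if $G$ is compact. Otherwise let $\cl(A)$ be the disjoint union of $\gen A$ and the set of galaxies which meet $A$. In both cases $\cl(A)=\bigcup_{a\in A}\cl(a)$, each $\cl(a)$ is countable, and $\cl(\gen A)=\cl(A)$.

\begin{theorem}\label{simple}
The theory $T_G$ is simple, and for real sets $A,B,C$
$$A\ind_CB\quad\Leftrightarrow\quad\cl(A)\cap\cl(B)\subseteq\cl(C).$$
\end{theorem}
\begin{proof}
Write $A\ind^*_CB$ for the condition on the right. We apply Fact \ref{kimpillay}. Invariance, symmetry, transitivity, finite character and local character are immediate from the properties of $\cl$. For extension, given $a$ and $C\subseteq B$, form a free amalgam over $\gen C$ of $\gen B$ with a copy of $\gen{Ca}$, and embed it into $\C$ over $\gen B$.

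Let $M,A,B,c_1,c_2$ be as in the independence theorem. We may assume that $A$ and $B$ are substructures, so $A\cap B=M$. The structures $\gen{Mc_1}$ and $\gen{Mc_2}$ are isomorphic over $M$. Let $C=\gen{Mc}$ be an abstract copy of them with $C\cap(A\cup B)=M$. Since $\gen{Mc_1}\cap A=M$, we can give $A\cup C$ the structure of $A\cup\gen{Mc_1}$. In the same way we give $B\cup C$ the structure of $B\cup\gen{Mc_2}$, while $A\cup B$ keeps its structure from $\C$.

By the three independence assumptions, the cocycles of $A\cup B$, $A\cup C$ and $B\cup C$ are free over $M$. By the uniqueness in Lemma \ref{freecocycle}, they are restrictions of the free cocycle on $A\cup B\cup C$. So $A\cup B\cup C\in\K$ by Lemma \ref{glue}. Embed it into $\C$ over $A\cup B$. Then $c\ind^*_MAB$, and quantifier elimination gives $c\equiv_Ac_1$ and $c\equiv_Bc_2$.
\end{proof}

\begin{corollary}\label{onebased}
The theory $T_G$ is one-based, and hence CM-trivial.
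\end{corollary}
\begin{proof}
Let $a$ be a real tuple, possibly infinite, and $M$ a model. Take $a'\equiv_Ma$ with $a'\ind_Ma$. An automorphism over $M$ fixes every element of $\cl(M)$, so $\cl(a')\cap\cl(M)=\cl(a)\cap\cl(M)$. Hence also $a'\ind_aM$, and
$$\cb(a/M)=\cb(a'/M)\subseteq\bdd(a).$$

Now let $A$ and $B$ be sets of hyperimaginaries. Choose a real tuple $a$ with $A\subseteq\dcl(a)$ and $a\ind_AB$, and then a model $M$ with $B\subseteq\dcl(M)$ and $M\ind_Ba$. We get
$$\cb(a/M)\subseteq\bdd(a)\cap\bdd(B)\subseteq\bdd(A)\cap\bdd(B).$$
As $A$ and $B$ are independent over $\cb(a/M)$, the result follows.
\end{proof}

\section{Non-elimination of hyperimaginaries}

Let $E(x,y)$ be the equivalence relation $g(x,y)=1$. It is type-definable over $\emptyset$, so each class $a_E$ is a finitary hyperimaginary. If $G$ is compact, $x\mapsto g(a,x)$ identifies the classes with the elements of $G$, and $E$ is bounded. If $G$ is not compact, there are unboundedly many galaxies, and $E$ is unbounded. In either case, for every $a$ and every $u\in G$ there are unboundedly many sinks $b$ with $g(a,b)=u$.

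For a real set $A$, let $p_A(x)$ be the partial type which says that $x$ is a sink whose galaxy does not meet $A$. If $G$ is compact we only consider $A=\emptyset$.

\begin{lemma}\label{sinks}
The type $p_A$ is complete over $A$. For distinct realizations $b,b'$ with $g(b,b')\in\{1,\infty\}$, the type $\tp(bb'/A)$ depends only on $g(b,b')$.
\end{lemma}
\begin{proof}
We have $\gen{Abb'}=\gen A\cup\{b,b'\}$. In this structure, every pair involving $b$ or $b'$ is non-adjacent and has cocycle value $1$ or $\infty$. So it follows the sign rule, and both assertions follow by quantifier elimination.
\end{proof}

In particular, all sinks have the same type over $\emptyset$.

\begin{theorem}\label{lascar}
If $G$ is compact, then $\Gal(T_G)\cong G$ as topological groups. Two sinks have the same Lascar strong type if and only if they are $E$-equivalent.
\end{theorem}
\begin{proof}
Fix a sink $a$, and put $\pi(\sigma)=g(a,\sigma a)$ for $\sigma\in\Aut(\C)$. Since automorphisms preserve $g$,
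$$\pi(\sigma\tau)=g(a,\sigma a)g(\sigma a,\sigma\tau a)=\pi(\sigma)\pi(\tau).$$
This homomorphism is onto $G$, because all sinks are conjugate. For every $x\in\C$ we have
\begin{equation}\label{conj}
g(x,\sigma x)=g(x,a)\,\pi(\sigma)\,g(x,a)^{-1}.
\end{equation}
So $\pi(\sigma)=1$ if $\sigma$ has a fixed point, whence $\Autf(\C)\subseteq\ker\pi$.

Conversely, suppose $\pi(\sigma)=1$, and let $M$ be a model. Form a free amalgam over $\emptyset$ of $M\cup\sigma M$ with some model $N$ of $T_G$, and embed it into $\C$ over $M\cup\sigma M$. Then $N\prec\C$. By (\ref{conj}) we have $g(n,\sigma m)=g(n,m)$ for $n\in N$ and $m\in M$, and all these pairs follow the sign rule. Hence $\sigma|_M\cup\mathrm{id}_N$ is an isomorphism of substructures, and extends to an automorphism $\tau$. Now $\tau$ fixes $N$ and $\tau^{-1}\sigma$ fixes $M$, so $\sigma\in\Autf(\C)$.

Thus $\pi$ induces an isomorphism of groups $\Gal(T_G)\to G$. It is continuous by Fact \ref{galois}, applied to a model containing $a$, since $g(a,y)\in F$ is type-definable for closed $F$. A continuous bijection from a compact space to a Hausdorff space is a homeomorphism.

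Finally, let $b,b'$ be sinks and $\sigma b=b'$. By (\ref{conj}), $E(b,b')$ holds if and only if $\sigma\in\Autf(\C)$.
\end{proof}

Together with Fact \ref{galois} this gives:

\begin{corollary}
A topological group is the Lascar group of a simple theory if and only if it is compact Hausdorff. The theory can be chosen one-based, and countable if the group is metrizable.
\end{corollary}

We next show that for connected $G$ imaginaries cannot detect $E$.

\begin{lemma}\label{connected}
Suppose that $G$ is connected. Let $a$ realize $p_A$, and let $h$ be an $A$-definable function into an imaginary sort with $h(a)\in\bdd(Aa_E)$. Then $h$ is constant on $p_A$, so $h(a)\in\dcl^{eq}(A)$.
\end{lemma}
\begin{proof}
The class $a_E$ contains unboundedly many sinks. They realize $p_A$, so they are conjugate to $a$ over $Aa_E$, and $h$ takes only boundedly many values on them. Hence two of them have the same image. By Lemma \ref{sinks}, any two $E$-equivalent realizations of $p_A$ have the same image.

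Now $E$ is defined by the literals $\lambda$ with $1\in U_\lambda$. By compactness and (\ref{sandwich}), there is a neighbourhood $V$ of $1$ in $G$ such that $h(b)=h(b')$ for all realizations $b,b'$ of $p_A$ with $g(b,b')\in V$. For $u\in G$ choose a sink $b_u$ with $g(a,b_u)=u$. The map $u\mapsto h(b_u)$ is locally constant, and therefore constant. So $h$ is constant on the sinks in the galaxy of $a$. If $G$ is compact, we are done.

Otherwise, the partial type
$$p_A(y)\ \land\ h(y)=h(a)\ \land\ g(a,y)=\infty$$
is finitely satisfied by the $b_u$ with $u$ close to $\infty$. So some two realizations of $p_A$ in different galaxies have the same image. By Lemma \ref{sinks}, any two such realizations do.
\end{proof}

We come to the main theorem.

\begin{theorem}\label{main}
Let $G$ be a non-trivial connected locally compact group, and let $a$ be a sink. Then $T_G$ is simple and one-based, and the finitary hyperimaginary $a_E$ is not eliminable. Moreover:
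\begin{enumerate}
\item If $G$ is compact, then $a_E$ is bounded. All sinks have the same strong type, while their Lascar strong types are in bijection with $G$.
\item If $G$ is not compact, then $a_E$ is unbounded, and
$$\bdd(Ca_E)\cap\C^{eq}=\acl^{eq}(C)$$
for every set $C$ of imaginaries. In particular, $a_E$ is not weakly eliminable.
\end{enumerate}
\end{theorem}
\begin{proof}
A connected locally compact group is $\sigma$-compact, so $T_G$ is defined. It is simple and one-based by Theorem \ref{simple} and Corollary \ref{onebased}. An imaginary in $\dcl(a_E)$ lies in $\dcl(a)$, so it has the form $h(a)$ with $h$ definable over $\emptyset$. By Lemma \ref{connected} it lies in $\dcl^{eq}(\emptyset)$. But $a_E\notin\dcl(\emptyset)$, since $a$ has conjugates in other $E$-classes. Hence $a_E$ is not eliminable.

(1) Apply Lemma \ref{connected} to the quotient map of a $\emptyset$-definable finite equivalence relation. It shows that all sinks lie in one class. Their Lascar strong types are given by Theorem \ref{lascar}.

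(2) The conjugates of $a$ meet unboundedly many galaxies, so $a_E$ is unbounded. Let $i\in\bdd(Ca_E)$ be an imaginary; we must show $i\in\acl^{eq}(C)$. This is clear if $a_E\in\bdd(C)$, so suppose not. Choose a real set $A$ with $C\subseteq\dcl^{eq}(A)$ and $A\ind_Ca_E$. Then $a_E\notin\bdd(A)$. If the galaxy of $a$ contained a point $c\in A$, the class $a_E$ would be defined over $c$ by $g(c,x)=g(c,a)$. Hence $a$ realizes $p_A$.

Since $i\in\acl^{eq}(Aa)$, the finite set of conjugates of $i$ over $Aa$ has a code $h(a)$, with $h$ definable over $A$. All these conjugates lie in $\bdd(Aa_E)$, and hence so does $h(a)$. Lemma \ref{connected} gives $h(a)\in\dcl^{eq}(A)$, whence $i\in\acl^{eq}(A)$. As $A\ind_Ci$, we obtain $i\in\acl^{eq}(C)$.

For $C=\emptyset$ this says that every sequence of imaginaries in $\bdd(a_E)$ is bounded. It therefore cannot be interbounded with $a_E$.
\end{proof}

\begin{corollary}
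The theories $T_{\R/\Z}$ and $T_\R$ are countable, simple and one-based, and neither eliminates finitary hyperimaginaries. In the first, Lascar strong types differ from strong types. The second does not weakly eliminate hyperimaginaries.
\end{corollary}

Each of these two failures occurs without the other.

\begin{proposition}
If $G$ is compact, every hyperimaginary of $T_G$ is weakly eliminable. If $G$ is not compact, every type of a real tuple over a real set is a Lascar strong type.
\end{proposition}
\begin{proof}
Let $G$ be compact and $e$ a hyperimaginary. Choose a real tuple $a$ and a model $M$ with $e\in\dcl(a)\cap\dcl(M)$ and $a\ind_eM$. Put $D=\gen a\cap M$. Then $D\subseteq\bdd(e)$. By Theorem \ref{simple} we have $a\ind_DM$, so $e\in\bdd(D)$.

Now let $G$ be non-compact, $A$ a substructure, and $b\equiv_Ab'$. Choose a model $N\supseteq A$ such that $N\cup\gen{Abb'}$ is the free amalgam over $A$. By uniqueness of free amalgams, $N\cup\gen{Ab}$ and $N\cup\gen{Ab'}$ are isomorphic over $N$ by a map sending $b$ to $b'$. So $b$ and $b'$ have the same type over a model containing $A$.
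\end{proof}

By the results quoted in the introduction, $T_{\R/\Z}$ is neither low, nor supersimple, nor small. Our examples leave the following open.

\begin{question}
Do low simple theories eliminate hyperimaginaries? Is there a simple theory with a hyperimaginary which is not interbounded with any sequence of finitary ones? By \cite[Theorem 3.5]{PW} such a theory cannot be CM-trivial.
\end{question}

\section{Stable forking and thorn-forking in one-based theories}

In this section $G$ is connected and not compact, and we work in $\C^{eq}$. A simple theory has {\em stable forking} if every type over a model $M$ which forks over some $B\subseteq M$ contains an instance of a stable formula which forks over $B$. Following \cite{On}, a formula $\varphi(x,m)$ {\em strongly divides} over $C$ if $m\notin\acl^{eq}(C)$ and $\{\varphi(x,m'):m'\equiv_Cm\}$ is $k$-inconsistent for some $k$. It {\em thorn-divides} over $B$ if it strongly divides over some $C\supseteq B$. A type {\em thorn-forks} over $B$ if it implies a finite disjunction of formulas which thorn-divide over $B$.

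\begin{theorem}\label{forking}
For every set $B$ of imaginaries there are a model $M\supseteq B$ and a real $1$-type over $M$ which forks over $B$, but
\begin{enumerate}
\item contains no instance of a stable formula which forks over $B$, and
\item does not thorn-fork over $B$.
\end{enumerate}
\end{theorem}
\begin{proof}
Choose a sink $a$ with $a_E\notin\bdd(B)$, and a model $M\supseteq Ba$. Let $q(x)$ be the global type of a new sink with $g(x,z)=g(a,z)$ for all $z\in\C$, which follows the sign rule with every point of $\C$. It is consistent by Lemma \ref{glue} and complete by quantifier elimination. It is invariant under the automorphisms fixing $a_E$. If $b$ realizes $q|M$, then $a_E=b_E\in\dcl(b)\cap\dcl(M)$. So $q|M$ forks over $B$.

(1) Let $\varphi(x,y)$ be stable, possibly with parameters in $B$. By stability the set $\{m:\varphi(x,m)\in q\}$ is definable. It is invariant over $Ba_E$, so its canonical parameter lies in $\acl^{eq}(B)$ by Theorem \ref{main}(2). Suppose $\varphi(x,m)\in q$, and let $(m_k:k<\omega)$ be $B$-indiscernible with $m_0=m$. The $m_k$ have the same type over $\acl^{eq}(B)$, so all the $\varphi(x,m_k)$ belong to $q$. Thus $\varphi(x,m)$ does not divide over $B$, and by simplicity it does not fork over $B$.

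(2) If $q|M$ thorn-forks over $B$, then the global type $q$ contains a formula $\varphi(x,m)$ which strongly divides over some set $C\supseteq B$ of imaginaries. By invariance, $\varphi(x,m')\in q$ for every conjugate $m'$ of $m$ over $Ca_E$. By $k$-inconsistency there are only finitely many such conjugates. So $m\in\bdd(Ca_E)$, and Theorem \ref{main}(2) gives $m\in\acl^{eq}(C)$. This contradicts strong dividing.
\end{proof}

\begin{corollary}
The countable simple one-based theory $T_\R$ does not have stable forking, and in $T_\R^{eq}$ forking differs from thorn-forking. Both failures occur over every base set, in particular over models.
\end{corollary}

\begin{remark}
In the example of Freitag and Mutchnik \cite{FM}, stable forking fails because the independence relation itself has the order property. In a one-based theory the independence relation is stable \cite[Section 4]{PW}. So $T_\R$ also shows that stability of independence does not imply stable forking.
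\end{remark}

\begin{thebibliography}{99}

\bibitem{Ad} H. Adler, {\em Explanation of independence}, PhD thesis, Universit\"at Freiburg, 2005.

\bibitem{BH} D. Brower and C. D. Hill, {\em On weak elimination of hyperimaginaries and its consequences}, arXiv:1210.7883.

\bibitem{Bu} S. Buechler, {\em Lascar strong types in some simple theories}, J. Symbolic Logic 64 (1999), 817--824.

\bibitem{BPW} S. Buechler, A. Pillay and F. O. Wagner, {\em Supersimple theories}, J. Amer. Math. Soc. 14 (2001), 109--124.

\bibitem{CLPZ} E. Casanovas, D. Lascar, A. Pillay and M. Ziegler, {\em Galois groups of first order theories}, J. Math. Log. 1 (2001), 305--319.

\bibitem{CW} E. Casanovas and F. O. Wagner, {\em The free roots of the complete graph}, Proc. Amer. Math. Soc. 132 (2004), 1543--1548.

\bibitem{Ea} C. Ealy, {\em Thorn forking in simple theories, and a Manin--Mumford for T-modules}, PhD thesis, University of California, Berkeley, 2004.

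\bibitem{FM} J. Freitag and S. Mutchnik, {\em A counterexample to the stable forking conjecture}, arXiv:2609.00436.

\bibitem{HKP} B. Hart, B. Kim and A. Pillay, {\em Coordinatisation and canonical bases in simple theories}, J. Symbolic Logic 65 (2000), 293--309.

\bibitem{Kim98} B. Kim, {\em A note on Lascar strong types in simple theories}, J. Symbolic Logic 63 (1998), 926--936.

\bibitem{Kim01} B. Kim, {\em Simplicity, and stability in there}, J. Symbolic Logic 66 (2001), 822--836.

\bibitem{KP} B. Kim and A. Pillay, {\em Simple theories}, Ann. Pure Appl. Logic 88 (1997), 149--164.

\bibitem{KR} A. Kruckman and N. Ramsey, {\em Generic expansion and Skolemization in NSOP$_1$ theories}, Ann. Pure Appl. Logic 169 (2018), 755--774.

\bibitem{On} A. Onshuus, {\em Properties and consequences of thorn-independence}, J. Symbolic Logic 71 (2006), 1--21.

\bibitem{PW} D. Palac\'\i n and F. O. Wagner, {\em Elimination of hyperimaginaries and stable independence in simple CM-trivial theories}, Notre Dame J. Form. Log. 54 (2013), 541--551; arXiv:1006.5526.

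\bibitem{PP} A. Pillay and B. Poizat, {\em Pas d'imaginaires dans l'infini!}, J. Symbolic Logic 52 (1987), 400--403.

\bibitem{PoW} M. Pourmahdian and F. O. Wagner, {\em A simple positive Robinson theory with LSTP $\ne$ STP}, 2006.

\bibitem{Sh} Z. Shami, {\em Definability in low simple theories}, J. Symbolic Logic 65 (2000), 1481--1490.

\bibitem{Wa} F. O. Wagner, {\em Simple theories}, Kluwer Academic Publishers, 2000.

\bibitem{Zi} M. Ziegler, {\em Introduction to the Lascar group}, in: Tits buildings and the model theory of groups, London Math. Soc. Lecture Note Ser. 291, Cambridge University Press, 2002, 279--298.

\end{thebibliography}

\end{document}
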